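# The levels of reducible mod ℓ Galois representations: a converse to Ribet's lemma

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\ell\ge5$. We prove that an odd mod $\ell$ representation $\chi_1\oplus\chi_2$, with $(\chi_1/\chi_2)^{\pm1}$ not the cyclotomic character, arises from a newform with prescribed local behaviour if and only if it has non-split extensions in both directions with that behaviour. We deduce its exact list of levels, and in particular the conjecture of Billerey and Menares. In the cyclotomic case we solve Ribet's problem on weight 2 newforms of squarefree level with prescribed signs, where the only further obstruction is a Pfaffian.

## 1. Introduction

Fix a prime $\ell\ge5$ and an embedding $\overline{\mathbf Q}\subset\overline{\mathbf Q}_\ell$. Let $\varepsilon$ be the $\ell$-adic cyclotomic character, of Hodge–Tate weight $1$, and $\omega$ its reduction. Congruences are modulo the maximal ideal of $\overline{\mathbf Z}_\ell$. We say that $\bar\rho$ *arises from* a cuspidal newform $f$ if it is the semisimplified reduction of the $\ell$-adic representation $\rho_f$.

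### 1.1. Previous results

The main part of Billerey and Dieulefait's large image theorem [BD] gives necessary conditions for a newform of weight $k$ and level $N$ to be reducible mod $\ell$. We ask when this actually happens. For irreducible $\bar\rho$, the possible levels and local types were found by Diamond–Taylor [DT] and Gee [Ge]. For reducible $\bar\rho$, the best results known to me are the following.

* **Weight $k\ge4$.** Billerey and Menares conjectured the list of squarefree levels of $1\oplus\omega^{k-1}$ and proved it for prime levels [BM1, Conjecture 3.2]; see [BM2] for other characters. Levels with two prime factors are treated in [KM]. Deo [De] proved many cases, assuming that no prime of the level is $\equiv1$ and that a Selmer group has dimension at most one.
* **Weight 2.** Mazur [Ma] settled prime level. Ribet asked which squarefree levels and signs $a_p=\pm1$ occur. He and Yoo [Yo] settled two prime factors and several infinite families. Further families in [Yo] depend on a conjecture on Shimura curves, and others were left open. See also [WWE].
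* **Other levels.** Lang, Pollack and Wake [LPW] relate the numbers of congruent forms at levels $Np$ and $Np^2$ when $p\equiv\pm1$. The general lifting theorems of [FKP] add auxiliary primes to the level.

### 1.2. New results

Let $\bar\rho=\mathrm{diag}(\chi_1,\chi_2)$ be odd and unramified outside a finite set of primes $S\ni\ell$. Put $\chi=\chi_1/\chi_2$, and let $G_S$ and $G_p$ be the global and local Galois groups. Fix $k\ge2$ and a character $\psi$ of $G_S$ lifting $\det\bar\rho$, with $\psi\varepsilon^{1-k}$ of finite order.

A *type* $\mathcal C=(\mathcal C_p)_{p\in S}$ is a choice, for each $p$, of the closure of a geometrically irreducible component of the generic fibre of the framed lifting ring of $\bar\rho|_{G_p}$ with determinant $\psi$. At $p=\ell$ we use a potentially semistable lifting ring with weights $\{0,k-1\}$ and any fixed inertial type.

A newform *has type* $\mathcal C$ if, in some basis, $\rho_f$ is a lift of $\bar\rho$ to $G_S$ lying on every $\mathcal C_p$. A class $\beta\in H^1(G_S,\overline{\mathbf F}_\ell(\chi))$ or $\gamma\in H^1(G_S,\overline{\mathbf F}_\ell(\chi^{-1}))$ *lies on* $\mathcal C$ if the corresponding *line*
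$$\begin{pmatrix}\chi_1&t\beta\chi_2\\0&\chi_2\end{pmatrix}\quad\text{or}\quad\begin{pmatrix}\chi_1&0\\t\gamma\chi_1&\chi_2\end{pmatrix}\qquad\text{over }\overline{\mathbf F}_\ell[[t]]$$
lies on every $\mathcal C_p$. We use the same terminology for local classes.

**Theorem A.** *Suppose $\chi\ne\omega^{\pm1}$. There is a newform of type $\mathcal C$ if and only if there are non-zero classes $\beta$ and $\gamma$ lying on $\mathcal C$.*

"Only if" is a form of Ribet's lemma [Ri]. The converse is new. It has no restriction on the weight or the level, and no hypothesis on class groups.

Now let $k\ge2$ be even, $\ell>k+1$ and $\ell\nmid N$. By [BD, §2.3], a reducible representation arising from a newform in $S_k(\Gamma_0(N))$ has the form $\bar\nu^{-1}\omega^{k-1}\oplus\bar\nu$, with $\bar\nu$ unramified at $\ell$. Given any such character $\bar\nu$, let $\mathfrak c$ be its conductor. Let $\varphi$ be the primitive Dirichlet character given by the Teichmüller lift of $\bar\nu^{-2}$.

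**Theorem B.** *Suppose $(k,\varphi)\neq(2,1)$. Then $\bar\nu^{-1}\omega^{k-1}\oplus\bar\nu$ arises from a newform of weight $k$, level exactly $N$ and trivial character if and only if:*

1. *$N=\mathfrak c^2M$, with $M$ cube-free and prime to $\mathfrak c$;*
2. *if $p\,\|\,M$, then $\varphi(p)p^k\equiv1$ or $\varphi(p)p^{k-2}\equiv1$;*
3. *if $p^2\mid M$, then either $p\equiv1$, or $p\equiv-1$ and $\varphi(p)=1$;*
4. *$B_{k,\varphi}\prod_{p\mid N}(\varphi(p)p^k-1)\equiv0$, where $B_{k,\varphi}$ is the generalized Bernoulli number.*

For $k\ge4$ and every $N$, this gives exactly the reducible primes $\ell>k+1$ not dividing $N$. **The case where $\bar\nu=1$ and $N$ is squarefree is the Billerey–Menares conjecture.**

For Ribet's problem, let $N$ be squarefree and prime to $\ell$, and partition its prime factors as $P_+\sqcup P_-$. Call the partition *admissible* if $\omega\oplus1$ arises from a newform in $S_2(\Gamma_0(N))$ of level $N$ with $a_p=\pm1$ for $p\in P_\pm$. Put
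$$Q=\{q\in P_+:q\equiv1\},\qquad P_0=P_+\smallsetminus Q,\qquad \mathcal T=Q\cup P_-,\qquad s=|P_+|,\qquad m=|\mathcal T|.$$
The following conditions are necessary (Ribet; see [BD] and [Yo, Theorem 1.2]):
$$s\ge1,\qquad m\ge1,\qquad p\equiv-1\ \text{ for all }p\in P_-.\tag{1}$$

For $q\in\mathcal T$ there is a non-zero class $\gamma_q\in H^1(\mathbf Q,\mathbf F_\ell(-1))$, unique up to scalars, that is trivial at $\ell$ and unramified outside $q\ell$ (see Lemma 4). Let $0\to\mathbf F_\ell\to V_q\to\mathbf F_\ell(1)\to0$ be the corresponding extension. It splits uniquely over $G_\ell$, and over $G_p$ for $p\in P_0$.

With $S$ the set of primes dividing $N\ell$, let $\mathrm{Sel}(V_q)$ be the group of $\xi\in H^1(G_S,V_q)$ such that:

* (S1) the image of $\xi$ in $H^1(\mathbf Q,\mathbf F_\ell(1))=\mathbf Q^\times/\mathbf Q^{\times\ell}$ lies in the span of $P_0$;
* (S2) the $\mathbf F_\ell$-component of $\xi|_{G_\ell}$ is unramified;
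* (S3) the $\mathbf F_\ell$-component of $\xi|_{G_p}$ is zero for $p\in P_0$.

For $q\in Q$, fix a surjection $\log_q:\mathbf F_q^\times\to\mathbf F_\ell$.

**Theorem C.** *A partition satisfying (1) is admissible except in exactly the following two cases.*

* *(a) $\mathcal T=\{q\}$ and $\mathrm{Sel}(V_q)=0$.*
* *(b) $m=2$, $|P_0|=|Q|$, $\det(\log_qp)_{q\in Q,\,p\in P_0}\ne0$, and $\gamma_{q'}|_{G_q}\neq0$ whenever $q\in Q$ and $\mathcal T=\{q,q'\}$.*

*If $\mathcal T=\{q\}$, then $\dim\mathrm{Sel}(V_q)\equiv s\pmod 2$. In particular, (1) is sufficient whenever $s$ is odd or $m\ge3$.*

This makes [Yo, Theorem 1.6] unconditional and settles the cases left open there. We do not treat $\ell\le3$, nor $\chi=\omega^{\pm1}$ outside the setting of Theorem C.

### 1.3. Method

We deform the *split* representation. Away from the closed point, the reducible locus of the deformation space is a disjoint union of an upper triangular part and a lower triangular part. Grothendieck's connectedness theorem forces irreducible representations to join the two. Finiteness and modularity theorems of Skinner–Wiles [SW] and Pan [Pan] then produce a newform.

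Obtaining lifts from a presentation and a finiteness theorem is the method of Böckle and Khare–Wintenberger [KW]. Deo [De] used Pan's theorem in this way for a non-split $\bar\rho$. Connectedness is used in [SW] to propagate modularity.

## 2. Results that we use

Let $\mathcal O$ be the ring of integers of a sufficiently large finite extension of $\mathbf Q_\ell$, with residue field $\mathbf F$. Besides Poitou–Tate duality, the Greenberg–Wiles formula and local–global compatibility, we use the following.

**(I1) Connectedness** [SGA2, XIII, 2.1]. Let $B$ be a complete Noetherian local ring with irreducible spectrum of dimension $d$, and let $f_1,\dots,f_r\in\mathfrak m_B$. Then $V(f_1,\dots,f_r)$ stays connected after removing any closed subset of dimension $<d-r-1$.

**(I2) Modularity** [Pan, Theorem 1.0.2]. An odd, irreducible, residually reducible representation $G_S\to\mathrm{GL}_2(\overline{\mathbf Q}_\ell)$ that is potentially semistable with weights $\{0,k-1\}$, $k\ge2$, comes from a newform of weight $k$.

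**(I3) Finiteness** [Pan, Theorems 5.1.1 and 6.1.1]. The ordinary pseudodeformation rings of an odd reducible $\bar\rho$, with fixed determinant, are finite over the Iwasawa algebra of the inertial character at $\ell$. We need only the following consequence. Let $\rho$ be a lift of $\bar\rho$ over $\mathbf F'[[t]]$, with $\mathbf F'$ finite and $\det\rho$ constant. If $\rho|_{G_\ell}$ is reducible, with characters that are constant on inertia, then $\mathrm{tr}\,\rho$ is constant.

**(I4) Local rings.** The component $\mathcal C_p$ has dimension $4$ for $p\ne\ell$ and $5$ for $p=\ell$, and the inertial type is constant on it [Ge, Ki1]. It is stable under conjugation by matrices $\equiv1$. A completed tensor product of the rings of such components is a domain [BLGHT, Lemma 3.3].

A crystalline representation with weights $\{i,i+r\}$, $1\le r\le\ell$, and with reducible reduction is reducible (Fontaine–Laffaille; [BLZ]). The special fibre of $\mathcal C_\ell$ lies in the union of the special fibres of the crystalline lifting rings with such weights. This last statement follows from the geometric Breuil–Mézard theorem for $\mathrm{GL}_2(\mathbf Q_\ell)$ [EG, Pas, HT, Tu], and it is trivial in the situations of Theorems B and C.

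**(I5) Vanishing.** If $k\ge2$ and $\eta$ has finite order, then a class in $H^1(G_S,\overline{\mathbf Q}_\ell(\eta\varepsilon^{1-k}))$ that is de Rham at $\ell$ is zero.

Indeed, the local $H^1$ vanishes at $p\ne\ell$, and $H^1_g$ vanishes at $\ell$ [BK, §3]. The space of locally trivial classes is dual to a subspace of $H^2(G_S,\overline{\mathbf Q}_\ell(\eta^{-1}\varepsilon^k))$, which is zero by Soulé's theorem [So].

## 3. The reducible locus

Fix a complex conjugation $c_\infty$. Let $R^{\rm univ}$ classify the lifts
$$\rho=\begin{pmatrix}a&b\\c&d\end{pmatrix}$$
of $\bar\rho$ to $G_S$ with determinant $\psi$ and with $\rho(c_\infty)$ diagonal. Its tangent space over $\mathbf F$ is $H^1(G_S,\mathrm{ad}^0\bar\rho)$.

In this section, $(R,\mathfrak m)$ is any quotient of $R^{\rm univ}$ over which $\rho|_{G_\ell}$ factors through one of the potentially semistable rings of §1.2.

**Lemma 1.** *At every point of $\operatorname{Spec}R$ of characteristic $\ell$ we have $a=\chi_1$ and $d=\chi_2$, and either $b=0$ or $c=0$.*

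*Proof.* Every non-maximal prime of $R$ is an intersection of one-dimensional primes. After normalizing, it therefore suffices to treat points with values in some $\mathbf F'[[t]]$.

On each crystalline ring in (I4) we have the identities
$$\mathrm{tr}\,\rho(g_1g_2g_3)=\mathrm{tr}\,\rho(g_2g_1g_3)\quad(g_j\in G_\ell),\qquad \mathrm{tr}\,\rho|_{I_\ell}=\varepsilon^i+\varepsilon^{i+r},$$
because they hold at its $\overline{\mathbf Q}_\ell$-points. By (I4) they hold at our point, for some $i$ and $r$. The first shows that $\rho|_{G_\ell}$ is reducible over a finite extension. The second shows that its characters are constant on inertia.

By (I3), $\mathrm{tr}\,\rho=\chi_1+\chi_2$. The traces of $\rho(g)$ and $\rho(c_\infty g)$ determine $a(g)$ and $d(g)$. Finally, $b(g)c(h)=a(gh)-a(g)a(h)=0$. ∎

**Proposition 2.** *Let $\Sigma\subset\operatorname{Spec}R$ be closed, with $\Sigma\smallsetminus\{\mathfrak m\}$ connected. Suppose that $\Sigma$ contains a point of characteristic $\ell$ with $b\ne0$, and one with $c\ne0$. Then $\Sigma$ contains a point coming from a newform.*

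*Proof.* Consider a reducible $\overline{\mathbf Q}_\ell$-point of $R$. There $a$ and $d$ are de Rham characters, and the one of weight $0$ has finite order.

This order is bounded independently of the point. On $I_\ell$ the character occurs in the fixed inertial type. On $I_p$, for $p\ne\ell$, it differs from the Teichmüller lift of $\chi_1$ or $\chi_2$ by a character of order dividing $p-1$. Let $n$ be a multiple of all the orders that occur, and of the orders of $\chi_1$ and $\chi_2$. Define closed sets
$$X^+=\{c=0,\ d^n=1\},\qquad X^-=\{b=0,\ a^n=1\}.$$

If $d$ has weight $0$, then $c$ defines a coboundary by (I5). Since $c(c_\infty)=0$ and $a(c_\infty)\neq d(c_\infty)$, we get $c=0$. Similarly, $b=0$ if $a$ has weight $0$. So every reducible $\overline{\mathbf Q}_\ell$-point lies in $X^+\cup X^-$. By density, so does every reducible point of characteristic $0$. By Lemma 1, so does every point of characteristic $\ell$.

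On $X^+\cap X^-$ we have $\psi^n=1$, which forces characteristic $\ell$. Lemma 1 then gives $\rho=\bar\rho$. Hence $X^+\cap X^-=\{\mathfrak m\}$.

The connected set $\Sigma\smallsetminus\{\mathfrak m\}$ meets both $X^+$ and $X^-$, so it is not contained in their union. Therefore some product $b(g)c(h)$ is non-zero at a point of $\Sigma$, and hence at a one-dimensional point of $\Sigma$. That point has characteristic $0$ by Lemma 1, and its representation is irreducible. Apply (I2). ∎

The next lemma is Ribet's lemma in a family.

**Lemma 3.** *Let $z$ be an $\mathcal O$-point of $R^{\rm univ}$ with $\rho_z$ irreducible. There are a domain $\mathcal A$ and a map $R^{\rm univ}\to\mathcal A$ with the following properties.*

* *The family over $\mathcal A$ contains the lines of non-zero classes $\beta$ and $\gamma$, which come from lattices in $\rho_z$.*
* *Over $\mathcal A[1/\ell]$, the family is diagonally conjugate to $\rho_z$.*
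* *At a Zariski dense set of points, it is conjugate to $\rho_z$ by a matrix $\equiv1$.*

*Proof.* Let $\pi$ be a uniformizer. Write $b=\pi^ib'$ and $c=\pi^jc'$, where $i,j\ge1$ and $b',c'$ are non-zero mod $\pi$. Take
$$\mathcal A=\mathcal O[[t,u]]/(tu-\pi^{i+j}),\qquad \rho_{\mathcal A}=\begin{pmatrix}a&tb'\\uc'&d\end{pmatrix}.$$
Reducing modulo $(\pi,u)$ and $(\pi,t)$ gives two lines. Their cocycles are non-zero and vanish at $c_\infty$, so their classes are non-zero. The ring $\mathcal A[1/\ell]$ is a one-dimensional domain, so the points $t\in\pi^i(1+\pi\mathcal O)$ are dense. ∎

## 4. Proof of Theorem A

Suppose $f$ has type $\mathcal C$. Conjugating by a matrix $\equiv1$, we may assume that $\rho_f(c_\infty)$ is diagonal. The family of Lemma 3 lies on $\mathcal C$ by density. This gives $\beta$ and $\gamma$.

Conversely, let $R$ be the quotient of $R^{\rm univ}$ defined by $\mathcal C$. The lines of $\beta$ and $\gamma$ lie in $\operatorname{Spec}R$. By Proposition 2, it suffices to show that $\operatorname{Spec}R\smallsetminus\{\mathfrak m\}$ is connected. We use a presentation over the local rings, as in [Ki3, §4.1].

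Let $R^{\square}$ classify $\rho$ as in §3 together with matrices $g_p\equiv1$ in $\mathrm{SL}_2$, for $p\in S$. It is a power series ring over $R^{\rm univ}$ in $3|S|$ variables. The lifts $g_p^{-1}\rho g_p|_{G_p}$ make it an algebra over $R^{\rm loc}$, the completed tensor product of the unrestricted local lifting rings with determinant $\psi$.

Let $\theta$ be the induced map of tangent spaces, and put
$$K=\ker\Big(H^2(G_S,\mathrm{ad}^0\bar\rho)\to\bigoplus_{p\in S}H^2(G_p,\mathrm{ad}^0\bar\rho)\Big).$$
Then $R^\square$ is a quotient of $R^{\rm loc}[[z_1,\dots,z_r]]$, where $r=\dim\ker\theta$.

At most $\dim K+\dim\operatorname{coker}\theta$ relations are needed. To see this, note that a functional on the space of minimal relations gives a small extension of $R^\square$ over which the local representations lift. The obstruction to lifting $\rho$ lies in $K$. If it vanishes, the obstruction to matching the given local lifts lies in $\operatorname{coker}\theta$. If both vanish, the extension splits over $R^{\rm loc}$, and the functional is zero because $r$ is minimal.

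Write $h^i$ and $h^i_p$ for the dimensions of the global and local cohomology of $\mathrm{ad}^0\bar\rho$. By the Euler characteristic formulas, the two tangent spaces have dimensions
$$h^1+3|S|=3+h^2+3|S|,\qquad \sum_{p\in S}(h_p^1-h_p^0+3)=3+\sum_{p\in S}h_p^2+3|S|.$$
Since $\chi\ne\omega^{\pm1}$, we have $H^0(G_S,\mathrm{ad}^0\bar\rho(1))=0$. By Poitou–Tate duality the map defining $K$ is onto, so $\dim K=h^2-\sum h^2_p$. Hence $\dim K+\dim\operatorname{coker}\theta=r$.

Now impose $\mathcal C$. By (I4), a power series ring over $R$ in $3|S|$ variables is cut out by $r$ equations in a complete local domain of dimension $3|S|+2+r$. By (I1), its spectrum stays connected after removing the fibre over $\mathfrak m$, which has dimension $3|S|$. What remains maps onto $\operatorname{Spec}R\smallsetminus\{\mathfrak m\}$. ∎

## 5. Proof of Theorem B

Take $\chi_1=\bar\nu^{-1}\omega^{k-1}$, $\chi_2=\bar\nu$, $\psi=\varepsilon^{k-1}$ and $S=\{p:p\mid N\ell\}$. Then $\chi=\bar\varphi\omega^{k-1}\neq\omega^{\pm1}$. For $p\mid N$,
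$$\chi|_{G_p}=\omega\iff\varphi(p)p^{k-2}\equiv1,\qquad \chi^{-1}|_{G_p}=\omega\iff\varphi(p)p^k\equiv1.$$

By Mazur–Wiles [MW], the $\chi^{-1}$-part of the mod $\ell$ class group of the field cut out by $\chi$ is non-zero exactly when $B_{1,\chi}\equiv0$, where $\chi$ is Teichmüller lifted. Kummer's congruence gives $B_{1,\chi}\equiv B_{k,\varphi}/k$. Hence
$$H^1(\mathbf Q,\chi^{-1})\text{ has a non-zero everywhere unramified class}\iff B_{k,\varphi}\equiv0.\tag{2}$$
Such a class is trivial at $\ell$, because $\chi$ is ramified there.

**Necessity.** If $p\mid\mathfrak c$, then a lift of $\bar\rho|_{G_p}$ has no inertia invariants and has the same Swan conductor as $\bar\rho$. Its conductor exponent is therefore $2v_p(\mathfrak c)$.

If $p\nmid\mathfrak c\ell$, then inertia acts through a pro-$\ell$ group, so the exponent is at most $2$. Exponent $1$ means that $f$ is special at $p$, so $\chi|_{G_p}=\omega^{\pm1}$. For exponent $2$, a generator of tame inertia has eigenvalues $\zeta^{\pm1}\ne1$ of $\ell$-power order, and $\zeta^p=\zeta^{\pm1}$. Then either $p\equiv1$, or $p\equiv-1$ and Frobenius swaps the eigenlines. In the second case Frobenius has trace $0$, which gives $\varphi(p)=1$. This proves conditions 1–3.

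Let $\gamma\neq0$ be the class given by Lemma 3. By (I4), $\rho_f|_{G_\ell}$ is ordinary, with a subrepresentation lifting $\chi_1$. So $\gamma|_{G_\ell}=0$. For $p\ne\ell$, all of $H^1(G_p,\chi^{-1})$ is unramified unless $\chi^{-1}|_{G_p}=\omega$. Condition 4 now follows from (2).

**Sufficiency.** For each $p\mid N$ we choose $\mathcal C_p$ so that newforms on it have conductor exponent $v_p(N)$, and so that the following holds.

> $(*)$ All unramified classes of $H^1(G_p,\chi^{\pm1})$ lie on $\mathcal C_p$. If $\chi^{-1}|_{G_p}=\omega$, then all of $H^1(G_p,\chi^{-1})$ lies on $\mathcal C_p$.

Non-zero unramified classes exist only when $\chi|_{G_p}=1$. There are four cases.

*(i) Either $p\,\|\,M$, or $p\mid\mathfrak c$ and $\chi^{-1}|_{G_p}=\omega$.* Choose a character $\mu$ of $G_p$ with $\mu^2=\varepsilon^{k-2}$, lifting $\chi_1$ if $\chi^{-1}|_{G_p}=\omega$ and lifting $\chi_2$ otherwise. The lifts that are extensions of $\mu$ by $\mu\varepsilon$ form one irreducible component [Ki2, Corollary 2.6.7]. A newform on it is special at $p$, because its local component is generic. Property $(*)$ holds because $H^1(G_p,\mathcal O(1))\to H^1(G_p,\mathbf F(1))$ is onto.

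*(ii) Any other $p\mid\mathfrak c$.* If $\chi|_{G_p}=1$, take the unramified lifts twisted by the Teichmüller lift of $\bar\nu$. Otherwise take any component.

*(iii) $p^2\mid M$ and $p\equiv1$.* Take a component on which a generator of tame inertia has eigenvalues $\zeta^{\pm1}$ of order $\ell$. If $\chi|_{G_p}\ne1$, there is nothing to check. If $\chi|_{G_p}=1$, the scheme of lifts with this characteristic polynomial is irreducible, with generic point of characteristic $0$ [Ta, Lemma 3.1]. It contains every lift in characteristic $\ell$ on which inertia is unipotent, so $(*)$ holds.

*(iv) $p^2\mid M$ and $p\equiv-1$.* Let $\zeta$ have order $\ell$, and put $t_0=(\zeta+\zeta^{-1})/2$. Over the domain $\mathcal O[[x,y]]/(xy-t_0^2+1)$, send Frobenius and a generator of tame inertia to
$$\begin{pmatrix}\lambda&0\\0&-\lambda\end{pmatrix}\quad\text{and}\quad\begin{pmatrix}t_0&x\\y&t_0\end{pmatrix},\qquad\text{where }-\lambda^2=p^{k-1},\quad \lambda\equiv\chi_1(\mathrm{Frob}_p).$$
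This family contains the lines of both one-dimensional spaces $H^1(G_p,\chi^{\pm1})$. Take a component containing it.

At $\ell$, lift $\chi_1$ and $\chi_2$ to crystalline characters of weights $k-1$ and $0$ with product $\psi$. Their crystalline extensions form a saturated rank one submodule of the torsion-free module of all extensions. Its reduction is a line $\mathcal L\subset H^1(G_\ell,\chi)$. Take a crystalline component containing the family of these extensions over $\mathcal O[[t]]$. Then $\mathcal L$ lies on it.

Consider the classes in $H^1(G_S,\chi)$ that lie in $\mathcal L$ at $\ell$ and are unramified elsewhere. The Greenberg–Wiles formula bounds their dimension below by $\dim\mathcal L=1$. This gives $\beta$.

If $B_{k,\varphi}\equiv0$, then (2) gives $\gamma$. Otherwise $\chi^{-1}|_{G_p}=\omega$ for some $p\mid N$. Consider the classes in $H^1(G_S,\chi^{-1})$ that are trivial at $\ell$ and unramified outside $p\ell$. The same formula bounds their dimension below by $h^1(G_p,\omega)-h^0(G_p,\omega)=1$. This gives $\gamma$.

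By $(*)$, both classes lie on $\mathcal C$. Theorem A finishes the proof. ∎

## 6. Proof of Theorem C

Assume (1). Take $\mathcal O=\mathbf Z_\ell$, $\mathbf F=\mathbf F_\ell$, $\bar\rho=\mathrm{diag}(\omega,1)$ and $\psi=\varepsilon$. The count of §4 now gives one relation too many. We recover it from the reciprocity law.

Let $R$ be the quotient of $R^{\rm univ}$ classifying lifts that are finite flat at $\ell$. The local flat ring is formally smooth [CHT, §2.4.1], so §3 applies to $R$. In $\mathrm{ad}^0\bar\rho=\mathbf F(1)\oplus\mathbf F\oplus\mathbf F(-1)$, the flat classes at $\ell$ are, respectively, the Kummer classes of units, the unramified classes, and zero.

Conjugation by $\mathrm{diag}(t,1)$ preserves this deformation problem, so it grades the rings $R/\mathfrak m^n$ compatibly. The entry $b$ has *weight* $1$, the entries $a$ and $d$ have weight $0$, and $c$ has weight $-1$. We write $v_1,v_2$ for the standard basis vectors.

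### 6.1. A presentation

For $p\mid N$, let $\sigma_p$ be a Frobenius element and $\tau_p$ a generator of the $\ell$-part of tame inertia. Put $\Phi_p=\rho(\sigma_p)$, and let $n_p$ be the traceless part of $\rho(\tau_p)$. The traceless part of $\rho(\tau_p)^p$ is $h_pn_p$, where $h_p$ is a power series in $\det n_p$ with constant term $p$. The only local relation is
$$\Phi_pn_p=h_pn_p\Phi_p.\tag{3}$$

For $q\in Q$, write
$$\Phi_q=\begin{pmatrix}A_q&B_q\\C_q&D_q\end{pmatrix},\qquad n_q=\begin{pmatrix}\alpha_q&x_q\\y_q&-\alpha_q\end{pmatrix}.$$
The *local relations* at $q$ are the entries of $\Phi_qn_q-h_qn_q\Phi_q$. The upper right one is
$$r_q=E_q\,n_qv_2,\qquad\text{where } E_q=\big(A_q-h_qD_q,\ (1+h_q)B_q\big).$$

For $p\notin Q$, a unique matrix $\equiv1$ with diagonal entries $1$ conjugates $\Phi_p$ to $\mathrm{diag}(\lambda_p,p/\lambda_p)$. By (3), it conjugates $n_p$ to $\left(\begin{smallmatrix}0&x_p\\y_p&0\end{smallmatrix}\right)$, with $y_p=0$ unless $p\equiv-1$. Put $\kappa_p=\lambda_p^2/p$. The *local relations* at $p$ are
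$$r_p=x_p(\kappa_p-h_p)\qquad\text{and}\qquad y_p(\kappa_p^{-1}-h_p).$$

In both cases, the local lifting ring is a power series ring $\Omega_p$ in homogeneous coordinates, modulo the local relations. Put
$$\Omega=\mathbf Z_\ell[[\,x_p\ (p\mid N),\ \alpha_q\ (q\in Q),\ y_p\ (p\mid N,\ p\equiv\pm1)\,]],$$
where the variables $x,\alpha,y$ have weights $1,0,-1$.

**Lemma 4.** *The map $\Omega\to R$ is onto and is bijective on tangent spaces. Let $I$ be its kernel. Lift the remaining local coordinates homogeneously to $\Omega$, to get maps $\Omega_p\to\Omega$. Then the local relations generate $I$, and*
$$\sum_{p\mid N}\delta_pr_p\in\mathfrak m_\Omega I\qquad\text{for some }\delta_p\in\mathbf Z_\ell^\times.$$

*Proof.* The Selmer group of $\mathrm{ad}^0\bar\rho$ that is flat at $\ell$ and unramified elsewhere vanishes. For $\mathbf F(1)$ and $\mathbf F$ this is clear. For $\mathbf F(-1)$ it is Herbrand's theorem, since $B_2=1/6$. By the Greenberg–Wiles formula, the dual Selmer group vanishes too.

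Poitou–Tate duality now shows that global $H^2$ injects into the sum of the local ones, and that
$$H^1(G_S,\mathrm{ad}^0\bar\rho)\ \xrightarrow{\sim}\ H^1(G_\ell,\mathrm{ad}^0\bar\rho)/H^1_{\rm flat}\ \oplus\ \bigoplus_{p\mid N}H^1(G_p,\mathrm{ad}^0\bar\rho)/H^1_{\rm ur}.\tag{4}$$
This proves the first assertion. It also gives the classes $\gamma_q$ of §1.2.

Each functional $\phi:I/\mathfrak m_\Omega I\to\mathbf F$ defines a small extension of $R$ and an obstruction class $o(\phi)\in H^2(G_S,\mathrm{ad}^0\bar\rho)$. By smoothness, $o(\phi)$ is trivial at $\ell$.

Suppose $\phi$ kills the local relations. Then $o(\phi)$ is locally trivial, hence zero. By (4), the resulting lift can be made flat at $\ell$. So the extension splits, and $\phi=0$. Thus the local relations generate $I$.

For any $\phi$, consider the component of $o(\phi)$ in $H^2(G_S,\mathbf F(1))$. At $p\mid N$, the group $H^2(G_p,\mathbf F(1))\cong\mathbf F$ is detected by the relation $\sigma_p\tau_p\sigma_p^{-1}=\tau_p^p$. The local invariant at $p$ is therefore $\delta_p\phi(r_p)$, with $\delta_p\neq0$ independent of $\phi$. The invariants sum to zero, which proves the last assertion. ∎

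### 6.2. An alternating form

Write $\sum\delta_pr_p$ as a combination of local relations with coefficients in $\mathfrak m_\Omega$, and take the part of weight $1$. The local relations other than the $r_p$ have weight $\le0$. Their coefficients have positive weight, so they lie in the ideal generated by the $x_p$. Hence
$$\sum_{p\mid N}(u_pr_p+x_pj_p)=0,\tag{5}$$
where the $u_p$ are units, the $j_p$ lie in $I$, and all have weight $0$.

Let $\Omega'$ be the quotient of $\Omega$ by the $x_p$ for $p\in P_-$ and the $y_p$ for $p\in P_0$. It is a power series ring in $s+|Q|+m$ variables. Put
$$e_p=\kappa_p-p\quad(p\in P_0),\qquad e_p=\kappa_p^{-1}-p\quad(p\in P_-).$$
In $\Omega'$, the local relations at these primes become $x_pe_p$ and $y_pe_p$ respectively.

Let $U=\mathbf Z_\ell^{P_0}\oplus\bigoplus_{q\in Q}\mathbf Z_\ell^2$. Define a vector and a linear form over $\Omega'$ by
$$Z=\big((x_p)_{p\in P_0};\ (n_qv_2)_{q\in Q}\big),\qquad \mathcal E=\big((u_pe_p+j_p)_{p\in P_0};\ (u_qE_q+(j_q,0))_{q\in Q}\big).$$
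Equation (5) says that $\mathcal E(Z)=0$. Up to sign, the coordinates of $Z$ are distinct variables. By exactness of the Koszul complex, there is an alternating form $\mathbf A$ on $U\otimes\Omega'$ with
$$\mathcal E=\mathbf A(Z,\cdot).\tag{6}$$
We take $\mathbf A$ homogeneous. Index its rows and columns by the variables occurring in $Z$. Its $(x,x)$, $(x,\alpha)$ and $(\alpha,\alpha)$ blocks then have weights $-1$, $0$ and $1$.

### 6.3. A universal model

In this subsection only, the following are independent coordinates on an affine space $\mathbb A$ over $\mathbf Z_\ell$: an alternating form $\mathbf A$ on $U$, scalars $x_p$ for $p\in P_0$, and traceless matrices $n_q$ and row vectors $g_q$ for $q\in Q$. Define $Z$ as above.

For a tuple of lines $L=(L_q)\in\mathbf P:=(\mathbf P^1)^Q$, let $U_L\subset U$ be the rank $s$ subspace spanned by $\mathbf Z_\ell^{P_0}$ and the $L_q$. Define $\widetilde W\subset\mathbb A\times\mathbf P$ by
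$$n_qL_q=0,\quad g_qL_q=0\quad(q\in Q),\qquad \mathbf A(Z,U_L)=0,\qquad \det(\mathbf A|_{U_L})=0.\tag{7}$$
The first equation implies $Z\in U_L$. Let $W\subset\mathbb A$ be the image of $\widetilde W$. For $Q=\emptyset$, this is a variety studied by Huneke and Ulrich [HU].

**Lemma 5.** *$W$ is irreducible of codimension $s-1+2|Q|$ and dominates $\operatorname{Spec}\mathbf Z_\ell$. Let $w\in W(\mathbf F)$ be a point at which all $x_p$, $n_q$ and $g_q$ vanish. Then $\operatorname{Spec}\widehat{\mathcal O}_{W,w}$ is irreducible.*

*Proof.* The first two equations in (7) define a vector bundle $\mathcal N$ over $\mathbf P$, of rank $|P_0|+2|Q|$, with coordinates $(x,n,g)$. On a standard chart, $L_q$ is spanned by $l=(l_1,l_2)$, equal to $(1,t)$ or $(t,1)$. Then
$$n_q=\mu_q\,l\cdot\det(l,\cdot),\qquad n_qv_2=\mu_ql_1\,l.$$

Consider the map sending a point of $\mathcal N\times\mathrm{Alt}(U)$ to the coordinates of $Z$ and of $\mathbf A|_{U_L}$. It is flat, because $(\mu,t)\mapsto\mu t$ is flat. On the chart, $\widetilde W$ is the preimage of
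$$\{(z,A):\ Az=0,\ \det A=0\},$$
in which the locus $z\ne0$ is dense. So the locus $Z\ne0$ is dense in $\widetilde W$.

That locus is a subbundle of $\mathrm{Alt}(U)$ of corank $s-1$ over an open subset of $\mathcal N$. At its generic point each $n_q$ is non-zero and determines $L_q$. The first assertion follows.

Let $\mathbf A_0$ be the $\mathbf A$-coordinate of $w$, and let $\mathcal B$ be the completed local ring of $\mathrm{Alt}(U)$ at $\mathbf A_0$. Consider
$$\mathcal I=\{(\mathbf A,L,K):\ K\subset U_L\text{ is a line and }\mathbf A(K,U_L)=0\}.$$
This scheme is smooth over $\mathbf Z_\ell$ and proper over $\mathrm{Alt}(U)$.

Its fibre over $\mathbf A_0$ maps onto $\{L:\det(\mathbf A_0|_{U_L})=0\}$, and the fibres of this map are projective spaces. The target is non-empty. It is either all of $\mathbf P$, or the zero locus of the Pfaffian, a section of $\mathcal O(1,\dots,1)$. In both cases it is connected. Hence $\mathcal I_{\mathcal B}$ is connected. It is also regular, so it is irreducible.

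Consider the dense open subset of $\widetilde W$ where $Z\ne0$ and no $L_q$ equals $\langle v_2\rangle$. Through $K=\langle Z\rangle$, it is an open subset of a vector bundle over $\mathcal I$. It stays dense after the flat base change to $\mathcal B$. So $\widetilde W_{\mathcal B}$ is irreducible, and therefore so is $W_{\mathcal B}$.

Finally, $W_{\mathcal B}$ is a cone in the coordinates $(x,n,g)$. Its reduced ring is a graded domain $\bigoplus\mathcal B_i$, with $\mathcal B_0$ complete local. The completion of this ring at $w$ is the domain $\prod\mathcal B_i$. ∎

### 6.4. The criterion

Return to $\Omega'$. Let $f_q$ and $g_q$ be the first and second rows of $\Phi_q-q$. When $\det n_q=0$, we have $h_q=q$, and the equation $\det\Phi_q=q$ gives
$$E_q=(1+D_q)f_q-B_qg_q.\tag{8}$$

The elements $\mathbf A,x_p,n_q,g_q$ define a map $\operatorname{Spec}\Omega'\to\mathbb A$. The closed point maps to a point $w$ as in Lemma 5: take every $L_q=\langle v_1\rangle$, and note that the $(x,x)$ block vanishes at the closed point.

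Let $\Sigma\subset\operatorname{Spec}\Omega'$ be the preimage of $W$, intersected with $\{e_p=0:p\in P_-\}$. If $\mathbb A$ has relative dimension $d$, then $\Sigma$ is cut out of $\operatorname{Spec}(\widehat{\mathcal O}_{W,w}\widehat\otimes\,\Omega')$ by $d+|P_-|$ equations. The dimension exceeds the number of equations by
$$1-(s-1+2|Q|)+(s+|Q|+m)-|P_-|=2.$$
By Lemma 5 and (I1), **$\Sigma$ minus its closed point is connected.**

**Lemma 6.** *A point of $\operatorname{Spec}\Omega'$ lies in $\Sigma$ if and only if, over some extension of its residue field, there is an $L$ such that $\mathbf A|_{U_L}$ is degenerate and*
$$e_p=0\quad(p\in P_0\cup P_-),\qquad n_qL_q=(\Phi_q-q)L_q=0\quad(q\in Q).\tag{9}$$
*Moreover $\Sigma\subset\operatorname{Spec}R$. Given (9), degeneracy is automatic if $Z\neq0$.*

*Proof.* Equations (9) imply all the local relations, so they imply $I=0$. By (6) and (8), they then imply $\mathbf A(Z,U_L)=0$. It remains to show that (7), together with $e_p=0$ for $p\in P_-$, implies (9).

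Consider the subscheme of $\operatorname{Spec}\Omega'\times\mathbf P$ defined by these equations. Work in its local ring at a closed point, with maximal ideal $\mathfrak n$. Let $l_q$ span $L_q$, and let $\mathfrak b$ be the ideal generated by the $e_p$ for $p\in P_0$ and by the $f_ql_q$.

We have $n_q=\mu_ql_q\det(l_q,\cdot)$ with $\mu_q\in\mathfrak n$. Modulo $\mathfrak b$ we have $\Phi_ql_q=ql_q$, and hence $\det(l_q,\Phi_q\,\cdot)=\det(l_q,\cdot)$. So the local relations at $q$ lie in $\mu_q\mathfrak b$. Thus the image of $I$ lies in $\mathfrak n\mathfrak b$.

On the other hand, $\mathcal E(U_L)=0$ reads
$$u_pe_p=-j_p,\qquad u_q(1+D_q)f_ql_q=-(j_q,0)\,l_q.$$
So $\mathfrak b$ lies in the ideal generated by $I$. By Nakayama's lemma, $\mathfrak b=0$. ∎

Normalize $\gamma_q(\tau_q)=1$, and put $\gamma_y=\sum_{q\in\mathcal T}y_q\gamma_q$. The family $\left(\begin{smallmatrix}\omega&0\\ \omega\gamma_y&1\end{smallmatrix}\right)$ is the subscheme
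$$Y=\{\ell=x=\alpha=0\}=\operatorname{Spec}\mathbf F[[y_q:q\in\mathcal T]].$$
On $Y$, equations (9) say exactly that $L_q=\langle v_2\rangle$ whenever $\gamma_y|_{G_q}\ne0$. Call such an $L$ *allowed*.

Let $\mathbf A(y)$ be the restriction of $\mathbf A$ to $Y$. By their weights, its $(x,x)$ block is linear in $y$, its $(x,\alpha)$ block is constant, and its $(\alpha,\alpha)$ block is zero.

**Proposition 7.** *The partition is admissible if and only if $\mathbf A(y)|_{U_L}$ is degenerate for some non-zero $y\in\overline{\mathbf F}^{\,m}$ and some allowed $L$.*

*Proof.* The set of $y$ admitting such an $L$ is closed. It is a cone, because scaling $y$ can be compensated by rescaling the $\alpha$-coordinates and the form. By Lemma 6, the condition therefore says that $\Sigma\cap Y\ne\{\mathfrak m\}$.

Suppose this holds. Then $\Sigma$ has a point of characteristic $\ell$ with $c\ne0$. The line of the Kummer class of a prime in $P_+$ satisfies (9) with all $L_q=\langle v_1\rangle$, and it has $Z\ne0$. So $\Sigma$ also has a point of characteristic $\ell$ with $b\ne0$.

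Proposition 2 gives a newform of weight 2 and trivial character, whose level involves only primes dividing $N$. By (9), its restriction to $G_p$, for $p\in P_\pm$, is an extension of $\mu$ by $\mu\varepsilon$, with $\mu$ unramified and $\mu(\sigma_p)=\pm1$. By genericity it is special at $p$, with $a_p=\pm1$.

Conversely, such a newform gives a point of $\operatorname{Spec}\Omega'$ satisfying (9). So does the generic point of the family in Lemma 3. There $Z\ne0$, because the family contains the line of a class $\beta\ne0$, which is ramified at some $p\mid N$ by (4). Hence the whole family lies in $\Sigma$. It contains the line of $\gamma$, which lies in $Y$. ∎

### 6.5. Computing the form

Let $U_0$ be the space $U_L$ for which all $L_q=\langle v_2\rangle$. Its coordinates are the $x_p$ for $p\in P_0$ and the $\alpha_q$ for $q\in Q$. Put
$$\Omega_1=\Omega'/\big(\ell,\ x_q\ (q\in Q),\ (x,\alpha)^2\big)=\mathbf F[[y]]\oplus\mathcal M,$$
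where $\mathcal M$ is the module of linear forms in these coordinates.

In $\Omega_1$, every non-unit of weight $\ge0$ lies in $\mathcal M$, and $\mathcal M^2=0$. Expanding (3) shows that every local relation lies in $\mathcal M$. Those of weight $1$ vanish, and those of weight $0$ are $\pm y_qB_q$. So the part of $I\Omega_1$ of weight $\ge0$ is spanned by the $y_qB_q$. From (6) we obtain
$$\operatorname{rad}\big(\mathbf A(y)|_{U_0}\big)=\{\zeta:\ B_q(\zeta)=0\ \ (q\in Q),\quad e_p(\zeta)=0\ \ (p\in P_0)\}.\tag{10}$$

Let $\beta_p$ be the Kummer cocycle of $p$, normalized by $\beta_p(\tau_p)=1$. Then
$$B_q=\sum_{p\in P_0}\beta_p(\sigma_q)\,x_p.$$
Hence the $(\alpha,x)$ block of $\mathbf A(y)|_{U_0}$ is $(\log_qp)$, up to scaling its rows and columns.

**The case $m\ge2$.** Suppose first that $\gamma_y|_{G_q}=0$ for some $y\ne0$ and some $q\in Q$. Then $L_q$ may be any line. If $s$ is odd, the form is always degenerate. If $s$ is even, its Pfaffian is linear in a vector spanning $L_q$, so it has a zero. The partition is therefore admissible.

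Since $\dim H^1(G_q,\mathbf F(-1))=2$, this situation occurs whenever $m\ge3$ and $Q\ne\emptyset$. For $m=2$, it occurs exactly when the last condition in (b) fails.

Otherwise only $U_0$ is allowed. The polynomial $\det(\mathbf A(y)|_{U_0})$ is homogeneous of degree $|P_0|-|Q|$, and it is zero if that number is negative. Since $m\ge2$, it has a non-trivial zero unless it is a non-zero constant.

It is a non-zero constant exactly when $|P_0|=|Q|$ and $\det(\log_qp)\ne0$. In that case $Q\ne\emptyset$, and so $m=2$. This is exception (b).

**The case $\mathcal T=\{q\}$.** Only $U_0$ is allowed, and we may take $y=1$. We identify the radical (10) with $\mathrm{Sel}(V_q)$.

Let $H\subset H^1(G_S,V_q)$ be the subgroup defined by (S1) and (S2). Let $H'\subset U_0\otimes\mathbf F$ be the kernel of $B_q$ if $q\in Q$, and the whole space otherwise.

Over $\Omega_1/I\Omega_1$, the entries of $\rho(g)v_2-v_2$ are non-units of weights $1$ and $0$. So they can be evaluated at $y=1$ and any $\zeta\in H'$. Since $\mathcal M^2=0$, the result is a cocycle $\xi_\zeta$ with values in $V_q$. Its image in $H^1(G_S,\mathbf F(1))$ is $\sum x_p(\zeta)\beta_p$, so it satisfies (S1).

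Let $g$ satisfy $\omega(g)\ne1$. Expanding the determinant shows that
$$\det(\rho(g)-1)\text{ vanishes at }\zeta\iff\xi_\zeta(g)\in(g-1)V_q.\tag{11}$$
For $g\in I_\ell$ this determinant is zero, because $\mathrm{tr}\,\rho|_{I_\ell}=1+\varepsilon$. The elements with $\omega(g)\neq1$ generate $I_\ell$, so $\xi_\zeta$ satisfies (S2).

For $p\in P_0$, the element $e_p$ is a unit multiple of $\det(\Phi_p-1)$, and every homomorphism $G_p\to\mathbf F$ is unramified. By (11), condition (S3) at $p$ is therefore equivalent to $e_p(\zeta)=0$.

It remains to show that the map $H'\to H$, $\zeta\mapsto\xi_\zeta$, is bijective.

It is injective. The image of $\xi_\zeta$ in $H^1(G_S,\mathbf F(1))$ determines the $x_p(\zeta)$. If these vanish and $q\in Q$, then $\xi_\zeta$ is a homomorphism to $\mathbf F$ with value $-\alpha_q(\zeta)$ at $\tau_q$. Moreover $H^1(G_S,\mathbf F)$ injects into $H^1(G_S,V_q)$.

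For surjectivity we compare dimensions. The kernel of $H\to H^1(G_S,\mathbf F(1))$ consists of homomorphisms unramified at $\ell$, so it has dimension $|Q|$. A class $\beta$ in the image satisfies $\beta\cup\gamma_q=0$. If $q\in Q$, then $\beta$ is unramified at $q$ while $\gamma_q$ is ramified there, so local duality forces $\beta(\sigma_q)=0$. Hence $\dim H\le\dim H'$.

Thus $\mathrm{Sel}(V_q)$ is the radical of an alternating form on a space of dimension $s$. This proves the parity statement, and Proposition 7 gives exception (a). ∎

## References

* [BD] N. Billerey, L. Dieulefait, *Explicit large image theorems for modular forms*, J. London Math. Soc. 89 (2014).
* [BK] S. Bloch, K. Kato, *L-functions and Tamagawa numbers of motives*, Grothendieck Festschrift I (1990).
* [BLGHT] T. Barnet-Lamb, D. Geraghty, M. Harris, R. Taylor, *A family of Calabi–Yau varieties and potential automorphy II*, Publ. RIMS 47 (2011).
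* [BLZ] L. Berger, H. Li, H. J. Zhu, *Construction of some families of 2-dimensional crystalline representations*, Math. Ann. 329 (2004).
* [BM1] N. Billerey, R. Menares, *On the modularity of reducible mod l Galois representations*, Math. Res. Lett. 23 (2016).
* [BM2] N. Billerey, R. Menares, *Strong modularity of reducible Galois representations*, Trans. AMS 370 (2018).
* [CHT] L. Clozel, M. Harris, R. Taylor, *Automorphy for some l-adic lifts of automorphic mod l Galois representations*, Publ. IHÉS 108 (2008).
* [De] S. Deo, *Non-optimal levels of some reducible mod p modular representations*, arXiv:2206.06209.
* [DT] F. Diamond, R. Taylor, *Non-optimal levels of mod l modular representations*, Invent. Math. 115 (1994).
* [EG] M. Emerton, T. Gee, *A geometric perspective on the Breuil–Mézard conjecture*, arXiv:1109.4226.
* [FKP] N. Fakhruddin, C. Khare, S. Patrikis, *Lifting and automorphy of reducible mod p Galois representations over global fields*, Invent. Math. 228 (2022).
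* [Ge] T. Gee, *Automorphic lifts of prescribed types*, Math. Ann. 350 (2011).
* [HT] Y. Hu, F. Tan, *The Breuil–Mézard conjecture for non-scalar split residual representations*, arXiv:1309.1658.
* [HU] C. Huneke, B. Ulrich, *Divisor class groups and deformations*, Amer. J. Math. 107 (1985).
* [Ki1] M. Kisin, *Potentially semi-stable deformation rings*, J. AMS 21 (2008).
* [Ki2] M. Kisin, *Moduli of finite flat group schemes, and modularity*, Ann. of Math. 170 (2009).
* [Ki3] M. Kisin, *Modularity of 2-dimensional Galois representations*, Current Developments in Mathematics 2005.
* [KM] A. Kumar, P. K. Mishra, *Certain squarefree levels of reducible modular mod ℓ Galois representations*, arXiv:2410.16854.
* [KW] C. Khare, J.-P. Wintenberger, *Serre's modularity conjecture (II)*, Invent. Math. 178 (2009).
* [LPW] J. Lang, R. Pollack, P. Wake, *Counting level-raising congruences using modular representation theory*, arXiv:2609.05144.
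* [Ma] B. Mazur, *Modular curves and the Eisenstein ideal*, Publ. IHÉS 47 (1977).
* [MW] B. Mazur, A. Wiles, *Class fields of abelian extensions of Q*, Invent. Math. 76 (1984).
* [Pan] L. Pan, *The Fontaine–Mazur conjecture in the residually reducible case*, J. AMS 35 (2022).
* [Pas] V. Paškūnas, *On the Breuil–Mézard conjecture*, arXiv:1209.5205.
* [Ri] K. Ribet, *A modular construction of unramified p-extensions of $\mathbf Q(\mu_p)$*, Invent. Math. 34 (1976).
* [SGA2] A. Grothendieck, *Cohomologie locale des faisceaux cohérents et théorèmes de Lefschetz locaux et globaux*.
* [So] C. Soulé, *K-théorie des anneaux d'entiers de corps de nombres et cohomologie étale*, Invent. Math. 55 (1979).
* [SW] C. Skinner, A. Wiles, *Residually reducible representations and modular forms*, Publ. IHÉS 89 (1999).
* [Ta] R. Taylor, *Automorphy for some l-adic lifts of automorphic mod l Galois representations II*, Publ. IHÉS 108 (2008).
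* [Tu] S.-N. Tung, *On the automorphy of 2-dimensional potentially semi-stable deformations of $G_{\mathbf Q_p}$*, arXiv:1803.07451.
* [WWE] P. Wake, C. Wang-Erickson, *The Eisenstein ideal with squarefree level*, Adv. Math. 380 (2021).
* [Yo] H. Yoo, *Non-optimal levels of a reducible mod ℓ modular representation*, arXiv:1409.8342.
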